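\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newenvironment{demo}{\noindent\emph{\textbf{Proof:}}}{\hfill$\square$\par\medskip}
\newcommand{\topic}[1]{\par\vspace{4mm}\noindent{\bf\underline{#1}}\par\nobreak\vspace{1mm}\noindent}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Vc}{\mathcal{V}}
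\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Acc}{\operatorname{Acc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Generic Fermi acceleration for the Schr\"odinger equation\\ in periodically moving domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper deals with the large time behaviour of the equation
\begin{equation}
i\partial_t u(t)=-\Delta u(t)\qquad\text{on }\Omega(t/T)\tag{$\ast$}
\end{equation}
with Dirichlet conditions, where $\Omega(\cdot)$ is a $1$-periodic family of bounded domains of $\RR^N$. We prove that, in any dimension and for any period $T$, a generic smooth motion has no Floquet bound state. The energy of \emph{every} non-zero solution of $(\ast)$ then tends to infinity along a set of times of density one. For a generic period, the same holds for almost every motion, even if it is analytic or displaces only a small piece of the wall, and for explicit motions of any finite smoothness. No smallness, symmetry or condition on the spectral gaps is assumed. The key result is an alternative valid for each motion: either a generic period has no bound state, or some bound state depends holomorphically on the period. As byproducts, the smooth quantum Fermi--Ulam model has generically a purely singular continuous spectrum, and a generic time-periodic potential on a closed analytic manifold makes all the non-zero solutions unbounded in all the Sobolev spaces of positive order.
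\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}\label{section_intro}

Let $\Omega_0\subset\RR^N$, $N\geq1$, be a smooth bounded connected open set. We set $\TT=\RR/\mathbb{Z}$ and $Q=\TT\times\Omega_0$. A \emph{motion} is a map $h\in\Cc^2(\TT,\Cc^\infty(\overline\Omega_0,\RR^N))$ such that each $h(s,\cdot)$ is a diffeomorphism from $\overline\Omega_0$ onto its image $\overline\Omega(s)$. It is \emph{smooth} if $h\in\Cc^\infty(\overline Q,\RR^N)$. Running the motion with a period $T>0$ leads to
\begin{equation}\label{SE}
\left\{\begin{array}{ll}
i\partial_t u(t,x)=-\Delta u(t,x),\qquad & t\in\RR,\ x\in\Omega(t/T),\\
u(t,x)=0, & t\in\RR,\ x\in\partial\Omega(t/T).
\end{array}\right.
\end{equation}
Duca and Joly \cite{DJ} showed that \eqref{SE} generates a unitary flow and made its Hamiltonian structure explicit. The energy $\|\nabla u(t)\|_{L^2}^2$ is not conserved. Whether it can grow without bound is the quantum version of the acceleration problem of Fermi and Ulam \cite{Fermi,Ulam}.

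Let $M(h,T)$ be the monodromy operator, that is the flow over one period. Its eigenvectors, the \emph{bound states}, give solutions which are periodic up to a phase. We set
$$\Acc(h)=\{T>0\ :\ M(h,T)\text{ has no eigenvalue}\}.$$
If $T\in\Acc(h)$, then every solution escapes from every bounded range of energies (see Appendix \ref{app_rage}):
\begin{equation}\label{escape}
\forall E>0,\qquad \lim_{t\to+\infty}\frac1t\int_0^t\big\|\mathbf{1}_{[0,E]}\big(-\Delta_{\Omega(t'/T)}\big)u(t')\big\|_{L^2}^2\dd t'=0 .
\end{equation}
In particular, the energy of every non-zero solution tends to $+\infty$ in the mean and along a set of times of density one. We call such periods \emph{accelerating}.

For smooth driving, the literature mostly points towards stability. A classical particle between two smoothly oscillating walls never accelerates \cite{LL}. For quantum systems with growing spectral gaps, such as \eqref{SE} with $N=1$, Howland \cite{Howland} excluded absolutely continuous spectrum. KAM methods give pure point spectrum for small perturbations and most frequencies \cite{DS,EK}.

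The known instability results rely on special structures. Some use singular driving and exact resonances: kicks in \cite{CG,DBF}, jumps of the velocity of the wall in \cite{Seba,DZ}. Others use potentials designed for the purpose \cite{Bourgain}. Maspero \cite{Maspero} asked whether instability is rare or common. He showed that it is generic among the pseudodifferential perturbations of order zero of the harmonic oscillator, at the resonant frequency. For moving domains, an adiabatic mechanism of acceleration was proposed in \cite{Turaev,DJT}, on heuristic and numerical grounds. The closest work to ours is the one of Hone, Ketzmerick and Kohn \cite{HKK}. For a driven particle in an interval, they argued that weakly avoided crossings accumulate everywhere and destroy all the bound states for a dense set of amplitudes. As they point out, their argument rests on an unproved assumption.

We prove a statement of this kind, with the period as the parameter, in every dimension and for every shape.

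\topic{Generic motions}
Our first result is the following.

\begin{theorem}\label{th_generic}
Let $T>0$. The smooth motions $h$ such that $M(h,T)$ has no eigenvalue form a dense $G_\delta$ subset of the set of smooth motions, endowed with the $\Cc^\infty$ topology. For these motions, all the solutions of \eqref{SE} satisfy \eqref{escape}.
\end{theorem}

As usual in such matters \cite{Simon}, the $G_\delta$ property is easy and the whole problem is the density. In \cite{CG}, it comes from a dense set of resonant parameters for which the spectrum can be computed. No such parameters are available here.

Theorem \ref{th_generic} follows from a more precise statement. Let $O\subset\RR^N$ be an open set meeting $\partial\Omega_0$. Let $\Xc$ be a separable Fr\'echet space continuously embedded in $\Cc^\infty(\overline Q,\RR^N)$. Let $(\rho_j)$ be a sequence of non-zero elements of $\Xc$ such that
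\begin{equation}\label{hyp_dense}
\text{the closure of $\operatorname{span}(\rho_j)$ in $\Cc^\infty(\overline Q,\RR^N)$ contains the fields supported in $\TT\times O$.}
\end{equation}
For instance, $\Xc$ may be a space of analytic fields, or of fields supported close to one point of $\partial\Omega_0$.

\begin{theorem}\label{th_ae}
Let $h_0$ be a smooth motion and let $\Uc$ be the open set of the $\rho\in\Xc$ such that $h_0+\rho$ is a motion. There exists $\Ec\subset\Uc$ such that $\Acc(h_0+\rho)$ is a dense $G_\delta$ subset of $(0,+\infty)$ for all $\rho\in\Uc\setminus\Ec$, and which is small in both following senses.
\begin{enumerate}
\item[(i)] The set $\Ec$ is meagre in $\Xc$.
\item[(ii)] If $(\omega_j)$ are independent real random variables without atoms and if $\rho=\sum\omega_j\rho_j$ converges almost surely in $\Xc$, then $\rho\notin\Ec$ almost surely.
\end{enumerate}
\end{theorem}

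\topic{Explicit motions}
No genericity in $h$ is needed if the motion has one singularity, however weak it is. We denote by $\Qc=\{(s,x):s\in\TT,\ x\in\Omega(s)\}$ the space-time domain.

\begin{theorem}\label{th_explicit}
Let $h$ be a motion and let $s_1>0$. Assume that $h$ is $\Cc^\infty$ on $[-s_1,0]\times\overline\Omega_0$ and on $[0,s_1]\times\overline\Omega_0$, and that $s\in[-s_1,0]\mapsto h(s)\in\Cc^3(\overline\Omega_0,\RR^N)$ is real analytic. If $\partial\Qc$ fails to be a $\Cc^\infty$ hypersurface along $\{s=0\}$, then $\Acc(h)$ is a dense $G_\delta$ subset of $(0,+\infty)$.
\end{theorem}

This applies to all the motions of the form
\begin{equation}\label{example}
h(s,y)=y+|\sin\pi s|^{2k+1}\rho(y),\qquad k\geq1,
\end{equation}
where the field $\rho$ is not everywhere tangent to $\partial\Omega_0$. They are of class $\Cc^{2k}$, with $k$ as large as one wishes.

\topic{An alternative for bound states}
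In Section \ref{section_floquet}, we describe the bound states as the eigenfunctions in $L^2(Q)$ of a Floquet Hamiltonian $K(T)$. This operator is affine in $T$, so it makes sense for complex periods. A \emph{holomorphic branch} is a pair of holomorphic maps $\theta:\DD\to\CC$ and $\Phi:\DD\to L^2(Q)\setminus\{0\}$ such that $K(z)\Phi(z)=\theta(z)\Phi(z)$, where $\DD\subset\{\Re z>0\}$ is a disc centred on the real axis. Everything rests on the next result.

\begin{theorem}\label{th_alt}
For every motion $h$, exactly one of the following holds:
\begin{enumerate}
\item[(i)] $\Acc(h)$ is a dense $G_\delta$ subset of $(0,+\infty)$;
\item[(ii)] $h$ has a holomorphic branch.
\end{enumerate}
\end{theorem}

The second case occurs for a domain at rest. Analytic perturbation theory cannot give Theorem \ref{th_alt}: the eigenvalues may be embedded in a spectrum of unknown type, and the eigenfunctions may have infinite energy. The theorem is related to the one of Gordon \cite{Gordon} and of del Rio, Makarov and Simon \cite{DMS} on rank one perturbations. There, the eigenvalue moves through a fixed background. Here, the perturbation is of second order and the background moves faster than the eigenvalue. Our main tool is that the equation becomes parabolic as soon as the period is not real.

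Theorem \ref{th_alt} is proved in Section \ref{section_alt}. In Section \ref{section_nobranch}, we show that a holomorphic branch of a smooth motion always crosses another generalized eigenfunction, and that a suitable displacement of the wall destroys it.

\topic{Some applications}
The method is not specific to moving walls. Let $Z$ be a closed connected real analytic Riemannian manifold of positive dimension, for example a flat torus, and consider
\begin{equation}\label{SE_pot}
i\partial_tu=-\Delta u+V(t/T,x)u\quad\text{on }Z,\qquad V\in\Cc^\infty(\TT\times Z,\RR).
\end{equation}

\begin{theorem}\label{th_pot}
For $(V,T)$ in a dense $G_\delta$ subset of $\Cc^\infty(\TT\times Z,\RR)\times(0,+\infty)$, Equation \eqref{SE_pot} has no bound state, and every non-zero solution is unbounded in $H^r(Z)$ for every $r>0$.

Moreover, let $\Xc$ be a separable Fr\'echet space of real analytic potentials, continuously and densely embedded in $\Cc^\infty(\TT\times Z,\RR)$. For all $V$ outside a meagre subset of $\Xc$, the same conclusions hold for a dense $G_\delta$ set of periods.
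\end{theorem}

In this statement, the set of periods cannot be required to have full measure, because of the reducibility theorem of \cite{EK}. In Section \ref{section_appli}, we also obtain purely singular continuous spectrum for the Fermi--Ulam model. Our results give no rate of growth, and they do not settle the alternative for a prescribed smooth motion such as a sinusoidal one.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Floquet Hamiltonian and complex periods}\label{section_floquet}

We keep the notations of \cite{DJ}. The points of $\Omega(s)$ are called $x$ and those of $\Omega_0$ are called $y$. Scalar products are antilinear on the left. We set $h^\sharp u=|\det D_yh|^{1/2}\,u\circ h$, $h_\sharp=(h^\sharp)^{-1}$ and $h_*v=v\circ h^{-1}$. By \cite[Section 3.1]{DJ}, in the variables $s=t/T$ and $v=h^\sharp u$, Equation \eqref{SE} reads
\begin{equation}\label{SEv}
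i\partial_sv=\big(TH(s)+B(s)\big)v\qquad\text{on }\Omega_0,
\end{equation}
where
$$H=-h^\sharp\Delta_xh_\sharp,\qquad B=-ih^\sharp\big[\operatorname{div}_x(A_h\,\cdot)+\la A_h|\nabla_x\,\cdot\ra\big]h_\sharp,\qquad A_h=-\tfrac12h_*\partial_sh .$$
The operator $H(s)$ is elliptic, self-adjoint on $H^2\cap H^1_0(\Omega_0)$, and $\la v|H(s)v\ra\geq c\|v\|^2_{H^1}$. The operator $B(s)$ is symmetric and of order one. The coefficients are $\Cc^1$ in $s$ and smooth in $y$. We denote by $U(s,s')$ the flow of \eqref{SEv} and we identify $M(h,T)$ with $U(1,0)$.

For $z\in\CC$, we set
$$K(z)=K_h(z)=-i\partial_s+B+zH=h^\sharp(-i\partial_s-z\Delta_x)h_\sharp .$$
We use the spaces
$$\Hc=L^2(Q),\qquad \Vc=L^2(\TT,H^1_0(\Omega_0)),\qquad \Wc=\Vc\cap H^1(\TT,H^{-1}(\Omega_0)),$$
and the space $\Dc$ of the functions of $\Cc^\infty(\overline Q)$ which vanish on $\partial Q$. The norm of $\Hc$ is written $\|\cdot\|$. The operator $K(z)$ is bounded from $\Wc$ to $\Vc'$. For $\Phi,\Psi\in\Wc$, we have $\la K(\overline z)\Psi|\Phi\ra=\la\Psi|K(z)\Phi\ra$ and
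\begin{equation}\label{imag}
\Im\la\Phi|(K(z)-\zeta)\Phi\ra=\Im z\,\la\Phi|H\Phi\ra-\Im\zeta\,\|\Phi\|^2 .
\end{equation}

\begin{prop}\label{prop_compact}
Let $(z_n,\zeta_n)\to(z,\zeta)$ and let $\Phi_n\in\Wc$. Assume that $\la\Phi_n|H\Phi_n\ra$ is bounded and that $(K(z_n)-\zeta_n)\Phi_n\to g$ in $\Hc$. Then a subsequence of $(\Phi_n)$ converges, weakly in $\Wc$ and strongly in $\Hc$, to a solution of $(K(z)-\zeta)\Phi=g$.
\end{prop}
\begin{demo}
The sequence is bounded in $\Vc$, hence in $\Wc$ by the equation. The embedding $\Wc\subset\Hc$ is compact by the Aubin--Lions lemma.
\end{demo}

For real periods, we recall the classical construction of Howland and Yajima \cite{Howland74,Yajima}.

\begin{prop}\label{prop_real}
For $T>0$, the operator $K(T)$ is essentially self-adjoint on $\Dc$. Its closure, still denoted by $K(T)$, does not have a compact resolvent. It has an eigenvalue if and only if $M(h,T)$ has one, and it then has one in $[0,2\pi]$. If $\Phi$ is an eigenfunction, then $\|\Phi(s)\|_{L^2(\Omega_0)}$ does not depend on $s$.
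\end{prop}
\begin{demo}
The maps $\Phi\mapsto U(\cdot,\cdot-t)\Phi(\cdot-t)$ form a unitary group on $\Hc$. By Kato's theorem on generators with constant domain \cite[Chapter 5]{Pazy}, this group preserves the space $\Cc^0(\TT,H^2\cap H^1_0)\cap\Cc^1(\TT,L^2)$, on which its generator is $-iK(T)$. This space is thus a core, and so is its dense subspace $\Dc$.

Write $M(h,T)=e^{-iA}$ with $0\leq A\leq2\pi$. The multiplication by the periodic unitary family $U(s,0)e^{isA}$ conjugates $-i\partial_s+A$ to $K(T)$. The remaining claims follow by expanding in Fourier series in $s$. In particular, $-i\partial_s+A$ is bounded on the infinite-dimensional space of the functions independent of $s$.
\end{demo}

For $z\notin\RR$, we consider $K(z)$ as an operator on $\Hc$ with domain $\{\Phi\in\Wc:K(z)\Phi\in\Hc\}$.

\begin{prop}\label{prop_complex}
\begin{enumerate}
\item[(i)] For $z\notin\RR$, the map $K(z):\Wc\to\Vc'$ is invertible. The operator $K(z)$ has a compact resolvent, which is holomorphic in $(z,\zeta)$ where it exists. Its adjoint is $K(\overline z)$ and $\Dc$ is a core.
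\item[(ii)] On the set where $\Im\zeta>0$ and either $\Im z<0$ or $z>0$, we have
\begin{equation}\label{dissip}
\|(K_h(z)-\zeta)^{-1}\|\leq1/|\Im\zeta|
\end{equation}
and the resolvent is strongly continuous in $(h,z,\zeta)$. The same holds if the signs of both imaginary parts are reversed.
\item[(iii)] For $t\geq0$ and $\Im z<0$, the contraction $e^{-itK(z)}$ is holomorphic in $z$. It is strongly continuous up to the half-line $z>0$.
\end{enumerate}
\end{prop}
\begin{demo}
(i) Depending on the sign of $\Im z$, the equation $K(z)\Phi=g$ is a forward or backward parabolic problem, periodic in time and coercive by \eqref{imag}. It is uniquely solvable in $\Wc$ by Lions' theorem \cite[Chapter 3]{LM}. The statements on the resolvent and the adjoint follow. If $g$ is smooth, then difference quotients in $s$ show that $\partial_s\Phi\in\Vc$, and elliptic regularity gives $\Phi\in H^1(\TT,L^2)\cap L^2(\TT,H^2\cap H^1_0)$. Since $\Dc$ is dense in this space, it is a core.

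(ii) The bound comes from \eqref{imag} or from self-adjointness. The strong continuity follows, because $\Dc$ is a common core on which $K_h(z)$ depends continuously on $(h,z)$.

(iii) The semigroup exists by the Hille--Yosida theorem. It is the strong limit of the holomorphic contractions $(1+itK(z)/n)^{-n}$. The continuity is given by (ii) and the Trotter--Kato theorem.
\end{demo}

Since $\Dc$ is always a core, the eigenvalue equation $K(z)\Phi=\theta\Phi$ is equivalent, for $\Phi\in\Hc$, to
\begin{equation}\label{weak}
\forall w\in\Dc,\qquad \la K(\overline z)w|\Phi\ra=\theta\la w|\Phi\ra .
\end{equation}
Next, we estimate how the parabolic smoothing degenerates near the real axis.

\begin{prop}\label{prop_parabolic}
Assume that $h$ is $\Cc^\infty$ on $[a,b]\times\overline\Omega_0$. Let $(z,\theta)$ range in a compact subset of $\{\Re z>0\}\times\CC$, with $\Im z<0$, and let $\Phi\in\Wc$ solve $K(z)\Phi=\theta\Phi$. Then, for all $k$ and all $a'\in(a,b)$,
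$$\|\Phi\|_{H^k((a',b)\times\Omega_0)}\leq C|\Im z|^{-p}\|\Phi\| .$$
Here $p$ depends only on $k$, and $C$ is uniform for $h$ in a compact set. For $\Im z>0$, the same holds on $(a,b')\times\Omega_0$ with $b'<b$.
\end{prop}
\begin{demo}
By parabolic regularity, $\Phi$ is smooth on $(a,b]\times\overline\Omega_0$, so we only have to follow the constants. Set $\eps=-\Im z$, $w=\partial_s^j\Phi$ and $g=(K(z)-\theta)w$. At each time,
$$\tfrac12\partial_s\|w\|_{L^2}^2+\eps\la w|Hw\ra=-\Im\theta\,\|w\|^2_{L^2}-\Im\la w|g\ra .$$
Let $\gamma(s)$ be a cut-off function supported in $I'=(a'',b]$, with $a''>a$. We multiply by $\gamma^2$, integrate, and use $\|w\|_{L^2}^2\leq\|w\|_{H^1}\|w\|_{H^{-1}}$. This gives
$$\eps\|\gamma w\|_{L^2(I',H^1)}\leq C\big(\|w\|_{L^2(I',H^{-1})}+\|g\|_{L^2(I',H^{-1})}\big).$$
If $j=0$, the right-hand side is at most $C\|\Phi\|$. If $j\geq1$, it is at most $C\sum_{l<j}\|\partial_s^l\Phi\|_{L^2(I',H^1)}$, as one sees by differentiating the equation $j-1$ and $j$ times. By induction on shrinking intervals, $\|\partial_s^j\Phi\|_{L^2((a',b),H^1)}\leq C\eps^{-j-1}\|\Phi\|$. The space derivatives are then given by the elliptic estimates for $H(s)$, which do not involve $\eps$.
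\end{demo}

\begin{coro}\label{coro_smooth}
Let $h$ be a smooth motion and let $(\theta,\Phi):\DD\to\CC\times\Hc$ be a holomorphic solution of \eqref{weak}. Then $\Phi(z)\in\Dc$ for all $z\in\DD$. Assume that $h_n\to h$ in $\Cc^\infty$ and that holomorphic solutions $(\theta_n,\Phi_n)$ associated with $h_n$ converge locally uniformly to $(\theta,\Phi)$. Then $\Phi_n(z)\to\Phi(z)$ in $\Cc^\infty(\overline Q)$, locally uniformly in $z$.
\end{coro}
\begin{demo}
By Propositions \ref{prop_parabolic} and \ref{prop_cauchy}, $\Phi$ is holomorphic with values in each $H^k(Q)$. Its trace on $\partial Q$ vanishes for $z\notin\RR$, hence for all $z$. For the same reason, $(\Phi_n)$ is locally bounded with values in each $H^k(Q)$. We conclude by interpolation.
\end{demo}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{th_alt}: the alternative}\label{section_alt}

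\subsection{A continuous curve of eigenvalues}\label{section_baire}
We fix $\delta=10^{-4}$. For a unit vector $f\in\Dc$, let $\Fc_f$ be the set of the pairs $(h,T)$ such that the spectral measure of $f$ for $K_h(T)$ has an atom of mass at least $1-\delta$ in $[0,2\pi]$. By Proposition \ref{prop_complex}(ii), this measure is weakly continuous in $(h,T)$. Hence $\Fc_f$ is closed and the position of the atom, which is unique, is continuous on $\Fc_f$.

Let $f$ run through a countable set which is dense in the unit sphere of $\Hc$. By Proposition \ref{prop_real}, the union of the sets $\Fc_f$ is the set of the pairs having a bound state. Thus
\begin{equation}\label{Gdelta}
\{(h,T):T\in\Acc(h)\}\text{ is a }G_\delta\text{ set.}
\end{equation}

The two cases of Theorem \ref{th_alt} exclude each other. We now fix $h$, we assume that $\Acc(h)$ is not dense and we construct a branch. Baire's theorem provides a compact interval $I\subset(0,+\infty)$ of positive length, a unit vector $f\in\Dc$ and a continuous function $\theta:I\to\RR$ such that
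\begin{equation}\label{atom}
\forall T\in I,\qquad\|f-\Pi(T)f\|^2\leq\delta,
\end{equation}
where $\Pi(T)$ is the orthogonal projector onto $\ker(K(T)-\theta(T))$.

For $t\geq0$, we set $F_t(z)=\la f|e^{-itK(z)}f\ra$. This function is holomorphic and bounded by $1$ in the lower half-plane, and it is continuous up to $I$. By \eqref{atom},
\begin{equation}\label{return}
\forall t\geq0,\ \forall T\in I,\qquad|F_t(T)-e^{-it\theta(T)}|\leq2\delta .
\end{equation}

\begin{prop}\label{prop_monotone}
The function $\theta$ is non-decreasing.
\end{prop}
\begin{demo}
Fix $t>0$. For $\eps>0$ small, $F=F_t(\cdot-i\eps)$ satisfies $|Fe^{it\theta}-1|\leq1/2$ on $I$. On this interval, we thus have $|\log|F||\leq1$ and a smooth determination of the argument such that $|\arg F+t\theta|\leq1$.

Let $p$ be the Poisson integral of $\mathbf{1}_I\log|F|$ in the lower half-plane. Since $\log|F|$ is subharmonic and non-positive, we have $\log|F|\leq p$. Equality holds on the interior of $I$, up to which both functions are smooth. There, the Cauchy--Riemann equations give
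$$-\partial_T\arg F=\partial_{\Im z}\log|F|\geq\partial_{\Im z}\,p=|\partial_T|\big(\mathbf{1}_I\log|F|\big),$$
where $|\partial_T|=(-\partial_T^2)^{1/2}$. We integrate against a non-negative test function $\gamma$ supported in the interior of $I$. We get $\int\gamma'\arg F\geq-C_\gamma$, hence $-t\int\gamma'\theta\geq-C'_\gamma$, with constants independent of $t$. Letting $t\to+\infty$ yields $\int\gamma'\theta\leq0$.
\end{demo}

\subsection{Bound states of finite energy}
For $a\in I$, let $\Nc_a=\{\Phi\in\Wc:K(a)\Phi=\theta(a)\Phi\}$. We say that $a$ is \emph{regular} if it is interior to $I$, if $\theta'(a)$ exists, and if the Hellmann--Feynman formula holds:
\begin{equation}\label{HF}
\forall\Phi,\Psi\in\Nc_a,\qquad\la\Psi|H\Phi\ra=\theta'(a)\la\Psi|\Phi\ra .
\end{equation}

\begin{prop}\label{prop_regular}
Almost every $a\in I$ is regular. If $a$ is regular, then $\Nc_a$ has finite dimension and its orthogonal projector $P_a$ satisfies $\|f-P_af\|^2\leq6\delta$.
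\end{prop}
\begin{demo}
By Proposition \ref{prop_monotone}, $\theta'$ exists almost everywhere. Consider the set
$$Y=\{(a,\Phi):a\in I,\ \Phi\in\Nc_a\}\subset I\times\Vc .$$
Call $a$ exceptional if some open set of $I\times\Vc$ meets $Y$, but only inside $\{a\}\times\Vc$. This open set may be taken in a countable basis and it determines $a$. So the exceptional points are countable.

If $a$ is not exceptional and $\Phi\in\Nc_a$, then $(a,\Phi)$ is a limit of points $(a_n,\Phi_n)\in Y$ with $a_n\neq a$. For $\Psi\in\Nc_a$, the symmetry of $K(a)$ gives
$$(a_n-a)\la\Psi|H\Phi_n\ra=(\theta(a_n)-\theta(a))\la\Psi|\Phi_n\ra .$$
This proves \eqref{HF} whenever $\theta'(a)$ exists.

Now let $a$ be regular and set $E=\theta'(a)\geq0$. By \eqref{HF} and Proposition \ref{prop_compact}, the unit ball of $\Nc_a$ is compact in $\Hc$, so $\dim\Nc_a<\infty$. For $\tau,\eps>0$, the function
$$w\longmapsto e^{i\tau\theta(a)/\eps}F_{\tau/\eps}(a+\eps w)-e^{-i\tau Ew}$$
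is holomorphic and bounded by $2$ in the lower half-plane. By \eqref{return}, its modulus on any bounded real interval is at most $2\delta+o(1)$ as $\eps\to0$. Poisson's formula at $w=-i$ gives
\begin{equation}\label{blowup}
\limsup_{\eps\to0}\big|e^{i\tau\theta(a)/\eps}F_{\tau/\eps}(a-i\eps)-e^{-\tau E}\big|\leq2\delta .
\end{equation}
Choose $\Lambda>0$ such that $\Lambda/(\Lambda+E)\geq1-\delta$ and set
$$\Phi_\eps=-i\Lambda\eps\big(K(a-i\eps)-\theta(a)-i\Lambda\eps\big)^{-1}f=\Lambda\int_0^\infty e^{-\Lambda\tau}e^{i\tau\theta(a)/\eps}e^{-i\tau K(a-i\eps)/\eps}f\dd\tau .$$
We have $\|\Phi_\eps\|\leq1$. By \eqref{blowup} and Fatou's lemma, $\liminf|\la f|\Phi_\eps\ra|\geq1-3\delta$. By \eqref{imag},
$$\la\Phi_\eps|H\Phi_\eps\ra+\Lambda\|\Phi_\eps\|^2=\Lambda\Re\la\Phi_\eps|f\ra\leq\Lambda .$$
Proposition \ref{prop_compact} then provides $\Phi\in\Nc_a$ with $\|\Phi\|\leq1$ and $|\la f|\Phi\ra|\geq1-3\delta$. Hence $\|P_af\|\geq1-3\delta$.
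\end{demo}

\subsection{Continuation of the eigenvalue in cones}
Although $\theta(a)$ need not be isolated in the spectrum of $K(a)$, it gives rise to an isolated eigenvalue when $z$ leaves the real axis transversally. In this subsection, $\eps$ stands for $|\Im z|$. We consider the double cone and the disc
$$C_a=\{z:|\Re z-a|<2\eps\},\qquad\BB_L(z)=\{\zeta:|\zeta-\theta(\Re z)|<L\eps\}.$$

\begin{prop}\label{prop_cone}
Let $a$ be regular, let $E=\theta'(a)$ and let $L>E$. For $z\in C_a$ close to $a$, the circle $\partial\BB_L(z)$ lies in the resolvent set of $K(z)$. Moreover, as $z\to a$ in $C_a$,
\begin{equation}\label{cone}
\sup_{\zeta\in\partial\BB_L(z)}\big\|\big(\theta(a)+E(z-a)-\zeta\big)(K(z)-\zeta)^{-1}-P_a\big\|\longrightarrow0 .
\end{equation}
\end{prop}
\begin{demo}
Let $z_n=a+\eps_n\omega_n\to a$ in $C_a$, with $|\Im\omega_n|=1$, and let $\zeta_n=\theta(a)+\eps_n\xi_n\in\partial\BB_L(z_n)$. Up to extraction, $\omega_n\to\omega$ and $\xi_n\to\xi$ with $|\xi-E\Re\omega|=L$. Since $L>E$, we have $\xi\neq E\omega$. Assume that
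$$(K(z_n)-\zeta_n)\Phi_n=\eps_ng_n$$
with $(\Phi_n)$ and $(g_n)$ bounded in $\Hc$. Dividing \eqref{imag} by $\eps_n$ shows that $\la\Phi_n|H\Phi_n\ra$ is bounded. By Proposition \ref{prop_compact}, up to extraction, $\Phi_n$ converges to some $\Phi\in\Nc_a$, strongly in $\Hc$ and weakly in $\Wc$. Testing the equation against $\Psi\in\Nc_a$ gives
$$\omega_n\la\Psi|H\Phi_n\ra-\xi_n\la\Psi|\Phi_n\ra=\la\Psi|g_n\ra .$$
By \eqref{HF}, we deduce that $P_ag_n\to(E\omega-\xi)\Phi$, that is
\begin{equation}\label{cone2}
(E\omega_n-\xi_n)\Phi_n-P_ag_n\longrightarrow0\quad\text{in }\Hc .
\end{equation}
In particular, one cannot have both $\|\Phi_n\|=1$ and $g_n\to0$. Thus, for $z$ close to $a$, the circle contains no eigenvalue and the resolvent is $O(1/\eps)$ on it. We may then apply \eqref{cone2} to any bounded sequence $(g_n)$, and this is \eqref{cone}.
\end{demo}

If $\dim\Nc_a>1$, the disc $\BB_L(z)$ could contain several eigenvalues. We exclude this by a boundary uniqueness argument.

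\begin{prop}\label{prop_sides}
There exist two regular points $a<b$ and $L>0$ with the following property. Let $z$ be a non-real point on the boundary of the square with diagonal $[a,b]$. Then the spectrum of $K(z)$ in $\overline\BB_L(z)$ is a single point $\theta(z)$, whose Riesz projector $\Pi(z)$ satisfies $K(z)\Pi(z)=\theta(z)\Pi(z)$. Both are continuous in $z$ and
\begin{equation}\label{sides}
|\theta(z)-\theta(\Re z)|\leq\frac{L\eps}5,\qquad\|f-\Pi(z)f\|\leq\frac1{40},\qquad\big\|(\theta(z)-\zeta)(K(z)-\zeta)^{-1}\big\|\leq2
\end{equation}
for all $\zeta\neq\theta(z)$ in $\overline\BB_L(z)$.
\end{prop}
\begin{demo}
For each regular point $a$, fix an integer $L\geq5(\theta'(a)+1)$. For $z\in C_a$ close to $a$, set
$$\Pi(z)=\frac1{2i\pi}\int_{\partial\BB_L(z)}(\zeta-K(z))^{-1}\dd\zeta,\qquad\theta(z)=\frac{\operatorname{Tr}(K(z)\Pi(z))}{\operatorname{rank}\Pi(z)},\qquad W(z)=(K(z)-\theta(z))\Pi(z).$$
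These objects depend on $L$ but not on $a$. They are holomorphic in $z$, since the contour may be kept locally fixed. By \eqref{cone}, $\Pi(z)\to P_a$ and $\big(K(z)-\theta(a)-\theta'(a)(z-a)\big)\Pi(z)=o(\eps)$. Hence
$$\theta(z)=\theta(a)+\theta'(a)(z-a)+o(\eps),\qquad W(z)=o(\eps).$$
Notice that $\sqrt{6\delta}<1/40$. There is thus an integer $n$ such that, for all $z\in C_a$ with $\eps<1/n$, the above objects are defined, $\|W(z)\|\leq\eps$, and \eqref{sides} holds for $\zeta\in\partial\BB_L(z)$.

The pairs $(L,n)$ are countable. So there is a set $A$ of regular points sharing the same pair, with positive outer measure and with diameter less than $1/n$. The truncated cones with vertices in $A$ fill the two sets
$$\Sc^\pm=\big\{z:\tfrac12\operatorname{dist}(\Re z,A)<\pm\Im z<1/n\big\}.$$
Each one is bounded by a rectifiable Jordan curve containing $\overline A$, which has positive length. The function $W$ is holomorphic and bounded in $\Sc^\pm$ and it tends to $0$ at each point of $\overline A$. By Theorem \ref{th_riesz}, $W\equiv0$.

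It follows that $\zeta\mapsto(\theta(z)-\zeta)(K(z)-\zeta)^{-1}$ is holomorphic in $\BB_L(z)$. The last bound of \eqref{sides} extends to the disc by the maximum principle. It remains to pick any $a<b$ in $A$: the non-real points of the sides of the square belong to $\Sc^\pm$.
\end{demo}

\subsection{Filling the square}
Let $\Tc^-$ and $\Tc^+$ be the lower and upper closed triangles into which $[a,b]$ cuts the square. At each $z\in\partial\Tc^\pm$, we now have an eigenvalue $\theta(z)$ and a projector $\Pi(z)$. They are given by \eqref{atom} on $[a,b]$ and by Proposition \ref{prop_sides} elsewhere. We set
$$\Phi(z)=\frac{\Pi(z)f}{\la f|\Pi(z)f\ra},\qquad z\in\partial\Tc^\pm .$$
To extend $(\theta,\Phi)$ inside $\Tc^-$, we add to $K(z)$ the rank one operator $i\sigma f\la f|\cdot\ra$. For large $\sigma$, the eigenvalue is far from the rest of the spectrum and the extension is easy. We then come back to $\sigma=0$ by analytic continuation, working only on $\partial\Tc^-$.

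\medskip\noindent\emph{Step 1: a resolvent bound.} For $z\in\partial\Tc^-$ and $\Im\xi>|\xi|/2$, we claim that
$$G(z,\xi)=-\xi\big(K(z)-\theta(z)-\xi\big)^{-1}$$
exists and has norm at most $4$. If $z$ is real, this is \eqref{dissip}. If $z$ is not real and $\theta(z)+\xi\in\overline\BB_L(z)$, this is \eqref{sides}. In the remaining case, $|\xi|\geq4L\eps/5\geq4|\Im\theta(z)|$. Then $\Im(\theta(z)+\xi)\geq|\xi|/4$ and \eqref{dissip} applies again.

Since $G(z,\xi)\Pi(z)=\Pi(z)$, we obtain
\begin{equation}\label{close}
\|G(z,\xi)f-f\|\leq5\|f-\Pi(z)f\|\leq1/8 .
\end{equation}
Moreover, for fixed $z$, we have $G(z,\xi)f\to\Pi(z)f$ as $\xi\to0$. For real $z$, this comes from the spectral theorem.

\medskip\noindent\emph{Step 2: the perturbed eigenvalue on the boundary.} Let $\sigma\neq0$ with $|\arg\sigma|<\pi/6$. If $|\eta-1|\leq1/4$, then $\xi=i\sigma\eta$ satisfies $\Im\xi>|\xi|/2$. By \eqref{close} and Rouch\'e's theorem, the equation
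$$\eta=\la f|G(z,i\sigma\eta)f\ra$$
has a unique root in this disc, and it is simple. This root is holomorphic in $\sigma$ and continuous in $z\in\partial\Tc^-\setminus\{a,b\}$. We set
$$\theta_\sigma(z)=\theta(z)+i\sigma\eta,\qquad\Phi_\sigma(z)=\eta^{-1}G(z,i\sigma\eta)f .$$
Then $\|\Phi_\sigma(z)\|\leq3/2$ and
\begin{equation}\label{gain}
\big(K(z)-\theta_\sigma(z)\big)\Phi_\sigma(z)=-i\sigma f,\qquad\la f|\Phi_\sigma(z)\ra=1 .
\end{equation}
As $\sigma\to0$, the pair $(\theta_\sigma,\Phi_\sigma)$ converges to $(\theta,\Phi)$, pointwise and boundedly on $\partial\Tc^-$.

\medskip\noindent\emph{Step 3: large $\sigma$.} Let $\sigma$ be real and large, let $z$ be any point of $\Tc^-$ and let $|\zeta-i\sigma|\leq\sigma/2$. Since $f\in\Dc$, the bound \eqref{dissip} gives, uniformly,
$$-\zeta(K(z)-\zeta)^{-1}f=f-(K(z)-\zeta)^{-1}K(z)f=f+O(1/\sigma).$$
After multiplication by $\zeta$, the equation $-i\sigma\la f|(K(z)-\zeta)^{-1}f\ra=1$ thus reads $\zeta=i\sigma+O(1)$. By Rouch\'e's theorem, it has a unique root in the disc $|\zeta-i\sigma|\leq\sigma/2$. By Proposition \ref{prop_complex}, this root and the vector $-i\sigma(K(z)-\zeta)^{-1}f$ are continuous on $\Tc^-$ and holomorphic inside. On $\partial\Tc^-$, they coincide with $\theta_\sigma$ and $\Phi_\sigma$ by uniqueness, since $|\theta_\sigma-i\sigma|\leq\sup|\theta|+\sigma/4$.

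\medskip\noindent\emph{Step 4: back to $\sigma=0$.} For $z\notin\partial\Tc^-$, consider the Cauchy integral
$$(\hat\theta_\sigma,\hat\Phi_\sigma)(z)=\frac1{2i\pi}\int_{\partial\Tc^-}\frac{(\theta_\sigma,\Phi_\sigma)(z')}{z'-z}\dd z' .$$
It is holomorphic with respect to $\sigma$ in the sector $|\arg\sigma|<\pi/6$. For large real $\sigma$, Step 3 shows that it vanishes if $z\notin\Tc^-$, and that for $z$ inside $\Tc^-$ and $w\in\Dc$,
$$\la K(\overline z)w|\hat\Phi_\sigma(z)\ra-\hat\theta_\sigma(z)\la w|\hat\Phi_\sigma(z)\ra=-i\sigma\la w|f\ra,\qquad\la f|\hat\Phi_\sigma(z)\ra=1 .$$
These are identities between holomorphic functions of $\sigma$, so they hold in the whole sector. We let $\sigma\to0$. The Cauchy integral $(\hat\theta,\hat\Phi)$ of $(\theta,\Phi)$ along $\partial\Tc^-$ vanishes outside $\Tc^-$. Inside $\Tc^-$, it satisfies \eqref{weak} and $\la f|\hat\Phi\ra=1$.

The same argument, with $-i\sigma$ in place of $i\sigma$, applies to $\Tc^+$. When we add the two integrals, the contributions of $[a,b]$ cancel. The sum is the Cauchy integral along the boundary of the square, which is holomorphic in the whole open square. It satisfies \eqref{weak} and $\la f|\hat\Phi\ra=1$ off the real axis, hence everywhere. Its restriction to a disc is a holomorphic branch, and Theorem \ref{th_alt} is proved.\hfill$\square$

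%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Motions without holomorphic branch}\label{section_nobranch}

\subsection{Existence of crossings}
Let $h$ be a smooth motion having a holomorphic branch $(\theta,\Phi)$ on $\DD$. A \emph{crossing} is a pair $(T,\ell)$, where $T\in\DD\cap\RR$ and $\ell$ is a non-zero continuous linear form on $\Cc^\infty(\overline Q)$, such that
\begin{equation}\label{crossing}
\forall w\in\Dc,\quad\ell\big((K(T)-\theta(T))w\big)=0\qquad\text{and}\qquad\ell(\Phi(T))=0 .
\end{equation}
Thus $\ell$ is a second, generalized, eigenfunction for the eigenvalue $\theta(T)$. Formula \eqref{HF} suggests that crossings exist, since states of high energy have steep eigenvalue curves. To prove it, we adapt the classical construction of generalized eigenfunctions \cite{Berezanskii} to the curve $T\mapsto(T,\theta(T))$.

\begin{prop}\label{prop_crossing}
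Every holomorphic branch of a smooth motion has a crossing.
\end{prop}
\begin{demo}
Let $T_0$ be the centre of $\DD$. If the kernel of $K(T_0)-\theta(T_0)$ in $\Wc$ contains some $\Psi\neq0$ orthogonal to $\Phi(T_0)$, we take $\ell=\la\Psi|\cdot\ra$. So we assume that this kernel is $\CC\Phi(T_0)$. Let $P$ be its orthogonal projector and set
$$\tilde K(z)=K(z)-\theta(z)+P .$$
If $\tilde K(T_0)\Psi=0$ with $\Psi\in\Wc$, then testing against $\Phi(T_0)$ gives $P\Psi=0$, whence $\Psi=0$.

\medskip\noindent\emph{Step 1: positivity.} Since $\theta$ is real on the real axis, we have $|\Im\theta(z)|\leq m|\Im z|$ near $T_0$ for some $m$. There exist $r>0$ and $C>0$ such that, for non-real $z$ with $|z-T_0|<2r$ and for $\Psi$ in the domain of $K(z)$,
$$(m+1)\|\Psi\|^2\leq\la\Psi|H\Psi\ra+C\|\tilde K(z)\Psi\|^2 .$$
Otherwise, we would have $z_n\to T_0$ and unit vectors $\Psi_n$ with $\la\Psi_n|H\Psi_n\ra\leq m+1$ and $\tilde K(z_n)\Psi_n\to0$. Proposition \ref{prop_compact} would give a unit vector of $\Wc$ in the kernel of $\tilde K(T_0)$. We also take $r$ so small that $P\Phi(z)\neq0$ for $|z-T_0|<2r$.

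With $g=\tilde K(z)\Psi$, the identity \eqref{imag} now yields
\begin{equation}\label{herglotz}
\frac{\Im\la\Psi|g\ra}{\Im z}\geq\la\Psi|H\Psi\ra-m\|\Psi\|^2\geq\|\Psi\|^2-C\|g\|^2 .
\end{equation}
Hence $\tilde K(z)$ is injective, and invertible by the Fredholm alternative. For non-real $z$, its inverse $R(z)$ is compact on $\Hc$ and holomorphic, and $R(\overline z)=R(z)^*$. By \eqref{herglotz}, we have $\|R(z)\|\leq C'/|\Im z|$, and $\la g|(Cz-R(z))g\ra$ has a non-negative imaginary part in the upper half-disc.

On $J=(T_0-r,T_0+r)$, consider the distributions
$$\mu_{g,g'}=\frac1{2i}\big(\la g|R(T-i0)g'\ra-\la g|R(T+i0)g'\ra\big),\qquad g,g'\in\Hc .$$
The boundary values exist because of the bound on $R$. The distribution $\mu_{g,g}$ is the boundary value of the non-negative harmonic function $\Im\la g|(Cz-R(z))g\ra$. By the Herglotz representation, it is a positive measure, whose mass is controlled by the value of this function at $T_0+ir$. Thus $\mu_{g,g}(J)\leq C''\|g\|^2$. By polarization, each $\mu_{g,g'}$ is a complex measure.

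\medskip\noindent\emph{Step 2: these measures do not all vanish.} Otherwise, each function $\la g|R(z)g'\ra$ extends holomorphically across $J$. Formula \eqref{cauchy} with $p=1$ expresses its value at $T_0$ as $\la g|R_0g'\ra$, where $R_0$ is a norm convergent integral of compact operators. So $R_0$ is compact. For $w\in\Dc$, the identity $R(z)\tilde K(z)w=w$ extends to $R_0\tilde K(T_0)w=w$. Since $\Dc$ is a core, the domain of $K(T_0)$ is compactly embedded in $\Hc$. This contradicts Proposition \ref{prop_real}.

\medskip\noindent\emph{Step 3: construction of $\ell$.} By density, there is a smooth $g_0$ such that $\mu=\mu_{g_0,g_0}\neq0$. For every Borel set $\beta\subset J$, the Cauchy--Schwarz inequality gives $|\mu_{g_0,g}(\beta)|^2\leq\mu(\beta)\mu_{g,g}(\beta)$. Therefore $\mu_{g_0,g}=(\Gamma g)\,\mu$, where $\Gamma:\Hc\to L^2(\mu)$ is linear and bounded.

Let $k>(N+1)/2$ and let $(e_n)$ be an orthonormal basis of $H^k(Q)$. The embedding $H^k(Q)\subset\Hc$ is Hilbert--Schmidt, so $\sum|\Gamma e_n(T)|^2<\infty$ for $\mu$-almost every $T$. For such $T$,
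$$\ell_T(g)=\sum_n\la e_n|g\ra_{H^k}\,\Gamma e_n(T)$$
is a continuous linear form on $H^k(Q)$. For each $g\in H^k(Q)$, we have $\ell_T(g)=\Gamma g(T)$ almost everywhere. In particular, $\ell_T(g_0)=1$ almost everywhere.

Let $w\in\Dc$. We can write $\tilde K(z)w=g_1+zg_2+\theta(z)g_3$ with fixed smooth functions $g_j$. The constant $\la g_0|R(z)\tilde K(z)w\ra$ has no jump across $J$, so
$$\mu_{g_0,g_1}+T\mu_{g_0,g_2}+\theta(T)\mu_{g_0,g_3}=0 .$$
This means that $\ell_T(\tilde K(T)w)=0$ almost everywhere. We apply this to a countable dense subset of $\Dc$. We find $T\in J$ such that $\ell_T\neq0$ and $\ell_T$ vanishes on $\tilde K(T)\Dc$.

Taking $w=\Phi(T)$ gives $\ell_T(P\Phi(T))=0$. Thus $\ell_T(\Phi(T_0))=0$ and $\ell_T$ vanishes on $(K(T)-\theta(T))\Dc$. The form $\la\Phi(T)|\cdot\ra$ also vanishes on this space, but not at $\Phi(T_0)$. These two forms are independent, and a non-zero combination of them satisfies \eqref{crossing}.
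\end{demo}

\subsection{Perturbation of a crossing}
Let $(T,\ell)$ be a crossing. In this subsection, $\theta$ and $\Phi$ stand for $\theta(T)$ and $\Phi(T)$. For $\rho\in\Cc^\infty(\overline Q,\RR^N)$, the differential operator $K_\lambda=K_{h+\lambda\rho}(T)$ depends smoothly on the small real number $\lambda$. We define the \emph{coupling}
$$c(\rho)=\ell\big(\partial_\lambda K_\lambda|_{\lambda=0}\,\Phi\big).$$
It is $\RR$-linear and continuous with respect to $\rho$.

\begin{prop}\label{prop_isolated}
Assume that $c(\rho)\neq0$. Then the branch is not a locally uniform limit of branches on $\DD$ of motions $h+\lambda_n\rho$ with $\lambda_n\to0$ and $\lambda_n\neq0$.
\end{prop}
\begin{demo}
Assume that such branches exist and let $(\theta_n,\Phi_n)$ be their values at $T$. By Corollary \ref{coro_smooth}, $\Phi_n\in\Dc$ and $\Phi_n\to\Phi$ in $\Cc^\infty(\overline Q)$. We have
$$\frac{\theta_n-\theta}{\lambda_n}\,\Phi_n=\frac{K_{\lambda_n}-K_0}{\lambda_n}\,\Phi_n+(K_0-\theta)\frac{\Phi_n}{\lambda_n}.$$
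The last term is annihilated by both $\la\Phi|\cdot\ra$ and $\ell$. Applying the first form shows that $(\theta_n-\theta)/\lambda_n$ is bounded. Applying the second one and using $\ell(\Phi_n)\to0$, we get $c(\rho)=0$.
\end{demo}

The next argument combines Hadamard's formula with unique continuation, as in the proofs of generic simplicity of eigenvalues \cite{Henry}. Some care is needed because $\ell$ is only a distribution.

\begin{prop}\label{prop_coupling}
If the open set $O$ meets $\partial\Omega_0$, then $c(\rho)\neq0$ for some $\rho$ supported in $\TT\times O$.
\end{prop}
\begin{demo}
We go back to the moving domain. Let $S=-i\partial_s-T\Delta_x-\theta$ and let $\varphi$ be a smooth extension of $h_\sharp\Phi$ to $\TT\times\RR^N$. The formula $\chi(u)=\ell(h^\sharp u)$ defines a non-zero distribution $\chi$ on $\TT\times\RR^N$, supported in $\overline\Qc$. By \eqref{crossing}, $\chi(Su)=0$ if $u$ vanishes on $\partial\Qc$. So there is a distribution $\beta$ on $\partial\Qc$ such that
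\begin{equation}\label{layer}
\forall u\in\Cc^\infty(\TT\times\RR^N),\qquad\chi(Su)=\beta(u_{|\partial\Qc}).
\end{equation}

Set $h_\lambda=h+\lambda\rho$. At $\lambda=0$, we have $\partial_\lambda(h_\lambda^\sharp u)=h^\sharp Xu$ with $Xu=\la h_*\rho|\nabla_xu\ra+\frac12\operatorname{div}_x(h_*\rho)u$. We differentiate the identity $(K_\lambda-\theta)h_\lambda^\sharp\varphi=h_\lambda^\sharp S\varphi$. Since $S\varphi=0$ in $\overline\Qc$, we get $\partial_\lambda K_\lambda|_{\lambda=0}\Phi=-h^\sharp SX\varphi$. As $\varphi$ vanishes on $\partial\Qc$, this gives
\begin{equation}\label{hadamard}
c(\rho)=-\beta\big(\la h_*\rho|\nu\ra\,\partial_\nu\varphi\big),
\end{equation}
where $\nu$ is the outward unit normal of $\partial\Omega(s)$.

Let $\Sigma=\{(s,h(s,y)):s\in\TT,\ y\in O\cap\partial\Omega_0\}$ and let $\Sigma_*$ be its open subset where $\partial_\nu\varphi\neq0$. This subset is dense in $\Sigma$. Indeed, if $\partial_\nu\varphi$ vanished on an open piece of $\partial\Qc$, then $\mathbf{1}_\Qc\varphi$ would solve $Su=0$ across this piece. By Theorem \ref{th_holmgren}, $\varphi$ would vanish on some $\Omega(s)$, and $\Phi$ would be zero by Proposition \ref{prop_real}.

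Assume that $c(\rho)=0$ for all $\rho$ supported in $\TT\times O$. By \eqref{hadamard}, $\beta$ vanishes on $\Sigma_*$. By \eqref{layer}, $\chi$ solves the transposed equation in $\Qc$ and in a neighbourhood of $\Sigma_*$. It vanishes outside $\overline\Qc$. Theorem \ref{th_holmgren} shows that $\chi$ vanishes near $\{s\}\times\Omega(s)$ for a dense open set of times $s$.

Let $s_0\in\TT$ and $g\in\Cc_0^\infty(\Omega(s_0))$. For test functions $\gamma(s)$ supported near $s_0$, the equation gives $\chi(\gamma'g)=i\chi(\gamma\,(T\Delta+\theta)g)$. By iteration, all the derivatives of the distribution $\gamma\mapsto\chi(\gamma g)$ have an order bounded by the one of $\chi$. This distribution is therefore a smooth function. It vanishes on a dense set, so it is zero. Hence $\chi$ is supported in $\partial\Qc$.

Let $d$ be a smooth defining function of $\Qc$. We have $\nabla_xd\neq0$ on $\partial\Qc$. Since $\chi$ has finite order, it vanishes on $d^{m+1}\Cc^\infty$ for $m$ large. For any $m\geq0$ and any smooth $g$, we have $\chi(S(d^{m+2}g))=0$ by \eqref{layer}, while
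$$S(d^{m+2}g)=-T(m+2)(m+1)|\nabla_xd|^2d^mg\quad\text{modulo }d^{m+1}\Cc^\infty .$$
So, if $\chi$ vanishes on $d^{m+1}\Cc^\infty$, it vanishes on $d^m\Cc^\infty$. By descending induction $\chi=0$, which is a contradiction.
\end{demo}

\subsection{Proof of Theorems \ref{th_ae} and \ref{th_generic}: generic motions}\label{section_generic}
Let $\Ec$ be the set of the $\rho\in\Uc$ such that $h_0+\rho$ has a holomorphic branch. By Theorem \ref{th_alt}, we only have to check that $\Ec$ is small.

Let $\DD\subset\{\Re z>0\}$ be a disc with rational real centre and rational radius. Let $\Bc$ be the separable Fr\'echet space of the holomorphic maps from $\DD$ to $\CC\times\Hc$. We denote by $\Ec_{\DD,j}$ the set of the $\rho\in\Uc$ such that $h_0+\rho$ has a branch on $\DD$ with a crossing satisfying $c(\rho_j)\neq0$. By \eqref{hyp_dense} and Propositions \ref{prop_crossing} and \ref{prop_coupling}, $\Ec$ is the countable union of the sets $\Ec_{\DD,j}$.

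Each line $\rho+\RR\rho_j$ meets $\Ec_{\DD,j}$ in a countable set. Indeed, for each $\lambda$ with $\rho+\lambda\rho_j\in\Ec_{\DD,j}$, choose a branch $b_\lambda$ as in the definition. By Proposition \ref{prop_isolated}, the pairs $(\lambda,b_\lambda)$ form a discrete subset of the separable metric space $\RR\times\Bc$.

Next, $\Ec_{\DD,j}$ is a Souslin set. To see this, fix $k$ and consider the points $(\rho,(\theta,\Phi),T,\ell)$ of the Polish space $\Uc\times\Bc\times(\DD\cap\RR)\times H^k(Q)'$. Condition \eqref{weak} on $\DD$ defines a closed set, on which $\Phi(T)\in\Cc^\infty(\overline Q)$ is continuous by Corollary \ref{coro_smooth}. The non-vanishing of $\Phi$, the identities \eqref{crossing} and the condition $c(\rho_j)\neq0$ then define a Borel set. The set $\Ec_{\DD,j}$ is the union over $k$ of the projections of these Borel sets. In particular, it has the Baire property and it is universally measurable \cite{Kechris}.

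The line $\RR\rho_j$ has a topological complement in $\Xc$. By the Kuratowski--Ulam theorem \cite{Kechris}, $\Ec_{\DD,j}$ is meagre. By Fubini's theorem, integrating first in $\omega_j$, the event $\sum_l\omega_l\rho_l\in\Ec_{\DD,j}$ has probability zero. This proves Theorem \ref{th_ae}.

\medskip
To prove Theorem \ref{th_generic}, it suffices by \eqref{Gdelta} to show the density. For $\kappa>0$, replacing $h$ by $\kappa h$ divides $H$ by $\kappa^2$ and leaves $B$ unchanged. Thus
$$M(\kappa h,T)=M(h,T/\kappa^2).$$
By Theorem \ref{th_ae} with $\Xc=\Cc^\infty(\overline Q,\RR^N)$, the smooth motions $h$ such that $\Acc(h)$ is dense form a dense set. For each of them, there are $\kappa$ arbitrarily close to $1$ with $T\in\Acc(\kappa h)$.\hfill$\square$

\subsection{Proof of Theorem \ref{th_explicit}: motions with a singularity}
By Theorem \ref{th_alt}, we have to exclude a holomorphic branch $(\theta,\Phi)$. At $s=0$, a branch satisfies the compatibility conditions of the past motion when $\Im z<0$, and those of the future motion when $\Im z>0$. We show that it satisfies both for all $z$, and that this forces it to vanish.

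\medskip\noindent\emph{Step 1: the trace at $s=0$.} For $g\in\Cc_0^\infty(\Omega_0)$, the equation shows that the function $s\mapsto\la g|\Phi(z)(s)\ra_{L^2(\Omega_0)}$ belongs to $H^1(\TT)$ and depends holomorphically on $z\in\DD$. So the trace $\Phi(z)(0,\cdot)$ is holomorphic with values in the distributions. We apply Proposition \ref{prop_parabolic} on $[-s_1,0]$ if $\Im z<0$, and on $[0,s_1]$ if $\Im z>0$. By Proposition \ref{prop_cauchy}, the trace is holomorphic on $\DD$ with values in $\Cc^\infty(\overline\Omega_0)$.

The function $u_z=e^{-i\theta(z)s}h_\sharp\Phi(z)$ solves $\partial_su_z=iz\Delta u_z$. It is smooth up to the boundary for $-s_1<s\leq0$ if $\Im z<0$, and for $0\leq s<s_1$ if $\Im z>0$.

\medskip\noindent\emph{Step 2: vanishing to infinite order.} Let $x_0\in\partial\Omega(0)$. Choose orthonormal coordinates $x=(x',x_N)$ centred at $x_0$, in which the tangent hyperplane is $\{x_N=0\}$. For $\pm s\geq0$, the set $\partial\Qc$ is locally a smooth graph $x_N=g_\pm(s,x')$. We still denote by $g_\pm$ the Taylor series at the origin. The points $x_0$ for which these two series differ form an open subset $\Sigma_0$ of $\partial\Omega(0)$. It is not empty, since $\partial\Qc$ is not smooth.

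Let $x_0\in\Sigma_0$ and let $\tau_z(x)$ be the Taylor series of $u_z(0,\cdot)$ at $x_0$. Consider the formal series
$$F_z(s,x)=\sum_{j\geq0}\frac{(izs)^j}{j!}\Delta^j\tau_z(x).$$
It solves $\partial_sF_z=iz\Delta F_z$ and its coefficients are holomorphic on $\DD$. For $\pm\Im z>0$, it is the Taylor series of $u_z$ from the side $\pm s\geq0$. The Dirichlet condition then gives $F_z(s,x',g_\pm(s,x'))=0$. By analytic continuation, both identities hold for all $z\in\DD$. Formal series form an integral domain and $g_+\neq g_-$, so $F_z$ is divisible by $(x_N-g_+)(x_N-g_-)$.

Give the weight $2$ to $s$ and the weight $1$ to each $x_j$. All the terms of $g_\pm$ have weight at least $2$. Assume that $F_z\neq0$. Its part of lowest weight is a polynomial $x_N^mq$, with $m\geq2$ and $q$ not divisible by $x_N$. This polynomial solves the same equation. But the coefficient of $x_N^{m-2}$ in $(\partial_s-iz\Delta)(x_N^mq)$ is $-izm(m-1)q_{|x_N=0}\neq0$. Hence $F_z=0$.

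\medskip\noindent\emph{Step 3: conclusion.} Let $\Im z<0$ and let $\Sigma_0'=h(0,\cdot)^{-1}(\Sigma_0)\subset\partial\Omega_0$. By Step 2, $\Phi(z)$ vanishes to infinite order on $\{0\}\times\Sigma'_0$, from the side $s\leq0$.

Continue $h_{|[-s_1,0]}$ analytically a little beyond $s=0$, and continue $\Phi(z)$ as a solution of the corresponding forward parabolic equation. By Theorem \ref{th_komatsu}, this solution is analytic in $s$ with values in $H^2(\Omega_0)$. Its normal derivative on $\Sigma_0'$ is thus analytic in $s$ and flat at $s=0$. So it vanishes on $(-s_1,0)\times\Sigma_0'$.

We extend $u_z$ by zero across this piece of the wall and apply Theorem \ref{th_holmgren}. We get $\Phi(z)=0$ on $(-s_1,0)\times\Omega_0$. This holds for $\Im z<0$, hence for all $z\in\DD$. For real $z$, Proposition \ref{prop_real} gives $\Phi(z)=0$, which is a contradiction.\hfill$\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
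\section{Some applications}\label{section_appli}

\subsection{The Fermi--Ulam model}
\begin{coro}\label{coro_FU}
Let $N=1$ and $T>0$. For a dense $G_\delta$ set of smooth motions, the spectrum of $M(h,T)$ is purely singular continuous.
\end{coro}
\begin{demo}
Write $\Omega(s)=(\alpha(s),\alpha(s)+l(s))$. We use the gauge transformation of \cite[Section 5.2]{DJ} and set, for $y\in(0,1)$,
$$u(Ts,\alpha+ly)=l^{-1/2}\exp\Big(\frac i{4T}\big(ll'y^2+2l\alpha'y\big)\Big)w(s,y).$$
In the time variable $\tau=\int_0^sl^{-2}$, we obtain
$$i\partial_\tau w=-T\partial_y^2w+\frac{l^2}{4T}\big(ll''y^2+2l\alpha''y-\alpha'^2\big)w$$
with Dirichlet conditions. By Howland's theorem \cite{Howland}, there is no absolutely continuous Floquet spectrum for a bounded, smooth and periodic perturbation of an operator with simple discrete spectrum whose $n$-th gap grows like a positive power of $n$. This applies here, and Theorem \ref{th_generic} removes the eigenvalues.
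\end{demo}

For these motions, every classical trajectory has bounded energy \cite{LL}, whereas every quantum state has unbounded energy. The same contrast holds for the explicit motions \eqref{example} with $k$ large and a generic period.

\subsection{Slow motions}
Let $h$ be a smooth motion such that $\Acc(h)$ is dense, and start from the ground state $\varphi_1$ of $\Omega(0)$. The adiabatic result \cite[Corollary 1.5]{DJ} says that $|\la\varphi_1|M(h,T)\varphi_1\ra|\to1$ as $T\to+\infty$. This cannot be uniform in the number of cycles. Indeed, for all $T\in\Acc(h)$, and thus for arbitrarily slow motions, Wiener's theorem gives
$$\frac1n\sum_{j=1}^n\big|\la\varphi_1|M(h,T)^j\varphi_1\ra\big|^2\ \xrightarrow[n\to\infty]{}\ 0 .$$

\subsection{Proof of Theorem \ref{th_pot}: periodic potentials}
Adding a constant to $V$ multiplies the monodromy operator by a phase. We may thus work, for each integer $n$, in the open set of the potentials $V>1-n$, with
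$$Q=\TT\times Z,\qquad B=0,\qquad H=-\Delta+V+n,\qquad\Dc=\Cc^\infty(Q).$$
Sections \ref{section_floquet} and \ref{section_alt} and Propositions \ref{prop_crossing} and \ref{prop_isolated} only use the properties of $H$ and $B$ listed after \eqref{SEv} and their smooth dependence on the parameter. They apply without change, with $V$ in place of $h$.

Only Proposition \ref{prop_coupling} has to be replaced. Let $V$ be real analytic and let $(T,\ell)$ be a crossing. The distribution $\ell$ solves the transposed equation on $Q$, and the coupling with a potential $\rho$ is $c(\rho)=T\ell(\rho\Phi)$. If $c\equiv0$, then $\ell$ vanishes on the open set $\{\Phi\neq0\}$. By Proposition \ref{prop_real}, this set meets each slice $\{s\}\times Z$. Theorem \ref{th_holmgren} gives $\ell=0$, which is excluded.

The argument of Section \ref{section_generic}, with a sequence $(\rho_j)$ dense in $\Xc$, now gives the absence of bound states in the second statement of Theorem \ref{th_pot}. An admissible space $\Xc$ exists, for instance the image of $L^2(Q,\RR)$ by the heat operator $e^{\partial_s^2+\Delta}$. Hence the pairs $(V,T)$ without bound state are dense in $\Cc^\infty\times(0,+\infty)$. They form a $G_\delta$ set by \eqref{Gdelta}. The growth of the Sobolev norms follows from the analogue of \eqref{escape}.\hfill$\square$

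%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Appendix}

\subsection{Continuous spectrum and escape}\label{app_rage}
Property \eqref{escape} is the periodic form of the RAGE theorem, see \cite{EV}. If a unitary operator $M$ has no eigenvalue and if $C$ is compact, then Wiener's theorem gives $\frac1n\sum_{j<n}\|CM^jv\|^2\to0$ for all $v$. We apply it to $C=\mathbf{1}_{[0,E]}(H(s))U(s,0)$, which has finite rank, and we integrate over $s\in[0,1]$ by dominated convergence.

\subsection{Two facts on holomorphic functions}
\begin{prop}\label{prop_cauchy}
Let $F$ be holomorphic on a disc $\DD$ with real centre $z_0$, with values in the distributions on $\omega=Q$ or $\omega=\Omega_0$. Assume that, on each smaller disc, $\|F(z)\|_{H^k(\omega)}\leq C|\Im z|^{-p}$ for $z\notin\RR$, where $p$ is an integer. Then $F$ is holomorphic on $\DD$ with values in $H^k(\omega)$, with local bounds depending only on $p$ and on the constants $C$.
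\end{prop}
\begin{demo}
Let $r$ be smaller than the radius of $\DD$ and set $q(z)=(z-z_0)^2-r^2$. For $|z-z_0|<r$, we have
\begin{equation}\label{cauchy}
F(z)=\frac1{2i\pi\,q(z)^p}\int_{|z'-z_0|=r}\frac{q(z')^pF(z')}{z'-z}\dd z' .
\end{equation}
On the circle, $|q(z')|=2r|\Im z'|$. So $q^pF$ is bounded there in $H^k(\omega)$.
\end{demo}

\begin{theorem}[F. and M. Riesz, see \cite{Pommerenke}]\label{th_riesz}
Let $F$ be holomorphic and bounded inside a rectifiable Jordan curve. If $F$ tends to $0$ at each point of a subset of the curve of positive length, then $F\equiv0$.
\end{theorem}
For a function with operator values, one applies this result to the matrix elements.

\subsection{Unique continuation and analyticity in time}
\begin{theorem}[Holmgren]\label{th_holmgren}
Let $z\neq0$ and let $u$ be a distribution solving $(\pm i\partial_s+z\Delta+V)u=0$ in an open subset $\omega$ of $\RR\times\RR^N$ or $\RR\times Z$, where $V$ is analytic. If $u$ vanishes near $(s_0,x_0)$, then it vanishes near the connected component of $(s_0,x_0)$ in $\omega\cap\{s=s_0\}$.
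\end{theorem}
This follows from the local uniqueness across non-characteristic hypersurfaces \cite[Theorem 8.6.5]{Hormander}. In a chart, one applies it to the hypersurfaces $|x-x_0|=r+\lambda(\tau^2-(s-s_0)^2)$, $|s-s_0|<\tau$, with $r$ and $\tau$ small and $\lambda\geq0$ increasing. One concludes by connectedness.

\begin{theorem}[Komatsu, see \cite{Komatsu,Tanabe}]\label{th_komatsu}
For $s\in[a,b]$, let $A(s)$ be generators of analytic semigroups on a Banach space $Y$, with a common dense domain $Y_1$. Assume that $s\mapsto A(s)$ is real analytic with values in the bounded operators from $Y_1$ to $Y$. Then every solution of $\partial_sv=A(s)v$ starting at $s=a$ is real analytic on $(a,b)$ with values in $Y_1$.
\end{theorem}

\end{document}
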